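\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\bx{\mathbf{x}}
\def\sT{\mathsf{T}}
\def\sS{\mathsf{S}}
\def\sN{\mathsf{N}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cR{\mathcal{R}}
\def\cE{\mathcal{E}}
\def\eps{\varepsilon}
\def\vt{\vartheta}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}\quad}
\title{Decay of large solutions of the 3D RVM system\\ without symmetry or compact support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the $3D$ relativistic Vlasov--Maxwell system (RVM) for arbitrarily large data with no symmetry. The distribution function may have polynomial tails in both position and momentum. The initial field need only decay like $|x|^{-3/2}$, the borderline rate for finite energy, with one more power for its gradient. We prove that the field decays uniformly in space like $t^{-1/3-\delta}$, that high momentum moments stay bounded for all time, and that the momentum of every particle converges. For data with such tails, X.~Wang had obtained polynomial growth of the field under cylindrical symmetry. The proof combines the dilation identity with a local estimate for particle acceleration that gains a power of the largest momentum, uniformly in the particle mass.
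\end{abstract}

\tableofcontents

\section{Introduction}

We consider the relativistic Vlasov--Maxwell system
\be\label{rvm}
\left\{\begin{array}{l}
\partial_t f+\hat v\cdot\nabla_x f+(E+\hat v\times B)\cdot\nabla_v f=0,\\[2pt]
\partial_tE=\nabla\times B-4\pi\int\hat v f\,dv,\qquad \partial_tB=-\nabla\times E,\\[2pt]
\nabla\cdot E=4\pi\int f\,dv,\qquad\nabla\cdot B=0,
\end{array}\right.
\ee
where $x,v\in\R^3$, $f\ge0$, $\hat v=v/\langle v\rangle$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. We write $F=(E,B)$.

X.~Wang \cite{W1,W2} proved that large cylindrically symmetric data with polynomial tails give global solutions, and that $\|F(t)\|_{L^\infty}$ grows at most polynomially. He asked whether the field decays. Global existence without symmetry has since been proved for compactly supported $f_0$ \cite{O}, with bounds that depend on the time interval. Our main theorem gives decay, without symmetry and for the same distribution functions as in \cite{W1}.

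\begin{theorem}\label{main}
There are absolute constants $C_1,\delta>0$ with the following property. Let $s\ge6$ be an integer, and let $F_0\in H^s(\R^3)$ and $f_0\ge0$ satisfy the constraints in \eqref{rvm} and
\be\label{data}
\sum_{|\alpha|\le s}\|(1+|x|+|v|)^{N_0}\nabla^\alpha_{x,v}f_0\|_{L^2}<\infty,\qquad N_0=10^{10}.
\ee
\begin{enumerate}
\item[(i)] The system has a global $H^s$ solution, and $\|F(t)\|_{L^\infty}\le C(1+t)^{C_1}$.
\item[(ii)] Suppose also that
\be\label{field}
|F_0(x)|+\langle x\rangle|\nabla F_0(x)|\le C\langle x\rangle^{-3/2}.
\ee
Then
\be\label{decay}
\|F(t)\|_{L^\infty}\le C(1+t)^{-1/3-\delta},\qquad
\Big\|\int f(t,\cdot,v)\,dv\Big\|_{L^\infty}\le C(1+t)^{-3\delta}.
\ee
Moreover, let $(X,V)$ be the characteristic starting at $(x,v)\in\operatorname{supp}f_0$, and put $R=1+|x|+|v|$. There is $V_\infty\in\R^3$ such that
\be\label{char}
\sup_{t\ge0}\langle V(t)\rangle\le CR^{10},\qquad
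|V(t)-V_\infty|+|X(t)/t-\hat V_\infty|\le CR^{11}t^{-\delta}\quad(t\ge1).
\ee
\end{enumerate}
The constants $C$ depend only on the data.
\end{theorem}

\begin{remark}
Part (i) is the theorem of \cite{W1} with the symmetry removed. It serves here as a step towards (ii), which is the main result. By \eqref{char}, $\iint\langle v\rangle^{N_0/20}f\,dx\,dv$ is bounded uniformly in time.
\end{remark}

\begin{remark}
Condition \eqref{field} holds if $\langle x\rangle^j\nabla^jF_0\in L^2$ for $0\le j\le3$, and it allows a Coulomb tail. Some such condition is needed for any rate, because vacuum solutions with $H^s$ data can decay arbitrarily slowly.
\end{remark}

\begin{remark}
We do not reach the rates $t^{-1}$ and $t^{-3}$ known for small data, and we do not claim that the exponents in \eqref{decay} are optimal. See section \ref{open}.
\end{remark}

\subsection{Previous results}

Glassey and Strauss showed that a solution continues while its momentum support is bounded \cite{GS86}, and they treated small data \cite{GS87}. Sharp decay is known when $f_0$ is small, even for a large field \cite{WY,Bi}. For large $f_0$ it is known outside a light cone \cite{Bi2}. We know of no earlier uniform bound or decay rate for $\|F(t)\|_{L^\infty}$ in the class of Theorem \ref{main}. For the nonrelativistic repulsive Vlasov--Poisson system with compactly supported data, Z.~Wang \cite{Z1} recently bounded the velocity support uniformly in time. He does so by proving decay of the velocity relative to the linear expansion, and Lemma \ref{qdecay} below is a statement of the same kind.

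We use the following result of Luk and Strain \cite[Theorems 1.5 and 5.7]{LS16}, in the form recalled in \cite{W1}.

\begin{theorem}\label{cont}
Data as in Theorem \ref{main} have a unique local $H^s$ solution. If it exists on $[0,T)$ with $T<\infty$ and $F\in L^\infty([0,T)\times\R^3)$, then it extends beyond $T$.
\end{theorem}

Several ideas in our proof come from earlier work.
\begin{itemize}
\item From \cite{O} we take the decomposition of the retarded force by momentum, distance and angles. We also take from it the integration by parts along source trajectories in a selected narrow angular region, with the resulting multiple of the receiver's force controlled by a lossy absolute bound.
\item The use of the energy flux through cones follows \cite{LS14}, and the change of variables along a moving cone is from \cite{Pa}.
\item The dilation identity goes back to \cite{GS84}; see \cite{IR,Pe} for its Vlasov--Poisson analogue.
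\item Multipliers like the one in Lemma \ref{mor} appear in \cite{GJP,Z2}.
\item Velocity averaging is used as in \cite{DL}, and the splitting into a majority and a tail as in \cite{W1}.
\end{itemize}
No estimate from \cite{O} or \cite{W1,W2} is assumed.

\subsection{Notation and preliminaries}

Constants in $\lesssim$ depend only on the data. Constants $C,c>0$ in exponents are absolute. A characteristic is named by its initial point $\omega=(x,v)$, its \emph{label}. We put $R=1+|x|+|v|$ and $d\mu=f_0\,d\omega$. By Sobolev embedding, $f_0\lesssim R^{-N_0}$.

For $m\ge1$, the substitution $(t,x,v,F)\mapsto(t/m,x/m,mv,m^2F)$ preserves $f$ and $\mu$. It turns \eqref{rvm} into the system for particles of mass $m$, with energy $p=(m^2+|v|^2)^{1/2}$ and velocity $\hat v=v/p$. We write $\gamma=p/m$. For any vector $a$,
\be\label{vol}
|\{v:\ \text{energy}\sim p,\ |\hat v-a|\le\vt\}|\lesssim p^3\vt^2\min(1,\vt p^2/m^2).
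\ee

\subsubsection*{The dilation current}
For $\bx=(t,x)$ with $|x|<t$, define
\[
\tau=\sqrt{t^2-|x|^2},\qquad h=tp-x\cdot v-m\tau,\qquad
q^2=h^2+2m\tau h=|tv-xp|^2-|x\times v|^2 .
\]
In the \emph{rest frame of} $\bx$, where $x=0$, the kinetic energy is $h/\tau$ and the momentum has size $q/\tau$. Both $h$ and $q$ are invariant under Lorentz transformations and under the scaling. Also, $q$ is constant along free motion. With $T[F]$ the Maxwell stress-energy tensor, the current
\be\label{J}
\cJ^\alpha=T^{\alpha\beta}[F]\,\bx_\beta+\int h\,(1,\hat v)^\alpha f\,dv
\quad\text{satisfies}\quad
\operatorname{div}\cJ=-\int\frac{mh}{\tau p}f\,dv .
\ee
Both parts of $\cJ$ are future causal, and its fluxes are invariant under the scaling.

\subsubsection*{Representation formula}
Let a \emph{source} characteristic meet the backward light cone of $(t,x)$ at $(s,y)$, with velocity $u$ and energy $p$. Put
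\[
r=t-s=|x-y|,\qquad n=(x-y)/r,\qquad\theta^2=1-n\cdot u .
\]
Then $|n-u|+m/p\lesssim\theta$, and $d\mu=\theta^2f\,dv\,dy$ on the cone. The Li\'enard--Wiechert field of the source is $F_\omega=(E_\omega,n\times E_\omega)$, where $E_\omega=E^C+E^R$ and
\[
E^C=\frac{m^2(n-u)}{p^2r^2\theta^6},\qquad
E^R=\frac1{r\theta^2}\,\partial_u\Big(\frac{n-u}{1-n\cdot u}\Big)\dot u .
\]
At the source let $G=(E+n\times B,\,n\cdot B)$ and $g=|G|+\theta^2|F|$. The energy flux density of the field through the cone is $|G|^2/8\pi$. The Lorentz force equals $E+n\times B+(u-n)\times B$. So it is $O(g/\theta)$, and its part orthogonal to $n$ is $O(g)$. Hence
\be\label{acc}
p|\dot u|+p|n\cdot\dot u|/\theta+\theta|\dot p|\lesssim g,\qquad
|E^R|\lesssim g/(rp\theta^4),\qquad n\cdot E^R=0 .
\ee
For a \emph{receiver} at $(t,x)$ with velocity $a$, put $\phi^2=1-n\cdot a$. The force exerted on it is
\[
\mathcal LE_\omega=\phi^2E_\omega+(a\cdot E_\omega)n=O(\phi|E_\omega|+|n\cdot E_\omega|).
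\]
Along the receiver we have $ds\,dy=\phi^2dt\,dy$.

Let $\rho_{p,\theta}$ and $e_{p,\theta}$ be the integrals of $f$ and $hf/\tau$ over the momenta with given dyadic sizes of $p$ and $\theta$. At points with $|x|\le t/3$,
\be\label{ps}
\rho_{p,\theta}\lesssim p^3\theta^2,\qquad \rho_{p,\theta}^2\lesssim p^2\theta^2e_{p,\theta}.
\ee
Indeed, if $p\gg m$ then $h/\tau\sim p$. If $p\sim m$, then $\theta\sim1$ and $\rho_{p,\theta}^{5/3}\lesssim me_{p,\theta}$.

Now let $m=1$. Extend each trajectory to $s\le0$ as $x+\sigma(s)\hat v$, where $\sigma$ is smooth, $\sigma(0)=0$, $\sigma'(0)=1$, $0\le\sigma'\le1$, and $\sigma'=0$ for $s\le-1$. For $t\ge0$,
\be\label{rep}
F=F^0+\int F_\omega\,d\mu ,
\ee
where $F^0$ solves the vacuum Maxwell equations. At $t=0$ the integral is a static Coulomb field plus a $C^1$ field with fast polynomial decay. So it is $O(\langle x\rangle^{-2})$, with gradient $O(\langle x\rangle^{-3})$. By Kirchhoff's formula, $|F^0|\lesssim1+t$. With $\varrho=\int\gamma f\,dv$, \eqref{acc} gives
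\be\label{crude}
|F(t,x)|\lesssim|F^0|+\frac1{1+t}+\int_{r\le t}\Big(\frac1{r^2}+\frac{|F|}r\Big)\varrho\,(t-r,y)\,dy .
\ee
Insert \eqref{crude} into itself once. The kernel of $\Box^{-2}$ is constant on the solid cone, and $\|F(s)\|_{L^2}\lesssim1$. Therefore
\be\label{sup}
\varrho\le M\ \text{in the past of }(t,x),\ M\ge1\quad\Longrightarrow\quad|F(t,x)|\lesssim M^2(1+t)^3 .
\ee

\subsection{An outline of the proof of Theorem \ref{main}}\label{outline}

A boost and a rescaling turn a neighbourhood of a late event, with $\tau=m$, into a region of unit size. In it the particles have mass $m$, and the energy of the motion relative to $x/t$ is at most logarithmic. We show that in such a region $q$ changes by a power less than its natural bound. This leads to $q\lesssim\tau^{1-\delta}$ along each characteristic, from which the theorem follows.

The local setting is as follows. Let $1\le m\le Q$, $\Gamma=Q/m$, $\lambda\ge\log Q$ and $Q^{-1/200}\le\eps\le1$. For $0.9\le t_-<t_+<1$, put
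\[
\Omega^+=[t_-,1]\times B_{1/4},\qquad\Omega_b=[t_++b,1]\times B_{0.1-b},\qquad\Omega=\Omega_0 .
\]
Take a solution with mass $m$ and a set of labels, the \emph{majority}. The other labels form the \emph{tail}. In the local setting, $f$ and $\mu$ are restricted to the majority. Write $F=F^1+F^e$, and assume the following.
\begin{enumerate}
\item[(H1)] In $\Omega^+$ we have $p\le Q$ on the support of $f$, and $|F^e|\le\min(\lambda m^{1/2},\eps m)$.
\item[(H2)] The current $\cJ$ formed with $F^1$ and $f$ has $\|\operatorname{div}\cJ\|_{L^1(\Omega^+)}\le\lambda$. Its flux through the part in $\Omega^+$ of any time slice or backward cone is at most $\lambda$.
\item[(H3)] In $\Omega$ we have $F^1=F^{\rm far}+\int\chi_0(s)F_\omega\,d\mu$. Here $0\le\chi_0\le1$, $|\chi_0'|\le\lambda$, and $\chi_0=0$ for $s\le t_-$. Along each $C^1$ curve in $\Omega$ whose velocity satisfies $1-|a|^2\ge\Gamma^{-2}$,
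\[
\int|E^{\rm far}+a\times B^{\rm far}|^2dt\le(\eps Q)^2,\qquad\int|F^{\rm far}|^2dt\le\lambda\Gamma^4 .
\]
\end{enumerate}
Call a majority label \emph{$b$-accelerated} if, on some time interval, its characteristic lies in $\Omega_b$, satisfies $q\ge bQ$, and changes $q$ by at least $b^2Q$.

\begin{proposition}\label{local}
There is an absolute constant $C_0\ge10$ such that the following holds for $Q$ large in terms of $\|f_0\|_{L^1\cap L^\infty}$. Assume (H1)--(H3) and $b:=\eps^{1/C_0}\le1/\lambda$.
\begin{enumerate}
\item[(a)] The $b$-accelerated labels have measure at most $b^{10}/Q$.
\item[(b)] If the labels that reach $q\ge\eps Q$ in $\Omega^+$ have measure at most $\eps/Q$, then no label is $b$-accelerated.
\end{enumerate}
\end{proposition}
\begin{proof}
Postponed to section \ref{proofloc}.
\end{proof}

The force estimates for a single particle are exactly critical. The gain in (a) comes from averaging over the receivers, and it then makes the estimate in (b) subcritical. Particles that move slowly relative to $x/t$ need a separate argument, because their number is not controlled by their energy. For them we use the energy flux past a faster receiver.

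\subsection{An open problem and the table of notations}\label{open}

It remains open whether $\|F(t)\|_{L^\infty}\lesssim t^{-1}$ for all these solutions. A ball of radius $t^{1/7}$, filled with relative velocities of size $t^{-2/7}$, has bounded $f$ and bounded dilation energy, but carries a field of size $t^{-5/7}$. The rate $t^{-1}$ therefore requires excluding a concentration that these two bounds allow.

\begin{center}
\begin{tabular}{|c|l|c|}
\hline
Notation & Meaning & Section\\\hline
$\tau,\ h,\ q$ & proper distance, relative energy, relative momentum & 1.2\\
$r,\ \theta,\ \phi$ & retarded distance, source angle, receiver angle & 1.2\\
$W$ & modified momentum & 3.1\\
$J_p,\ \cE_p,\ A$ & total impulse, energy, normalized impulse & 3.1\\
$\sN,\ D_p$ & number of pieces, bound in Lemma \ref{mor} & 3.2\\\hline
\end{tabular}
\end{center}

\section{Bootstrap argument: Proof of Theorem \ref{main}}

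In this section we assume Proposition \ref{local}. Given $\eps_1$, we always set
\[
b_1=\eps_1^{1/C_0},\qquad\eps_2=2b_1,\qquad b_2=\eps_2^{1/C_0}.
\]
Part (a) is used with $\eps_1$, and part (b) with $\eps_2$.

\subsection{Polynomial growth}

\begin{lemma}\label{poly}
As long as the solution exists, $\gamma\le100R+C(1+t)^{C}$ on every characteristic.
\end{lemma}
\begin{proof}
Fix $t_1>0$ such that the solution exists on $[0,2t_1]$. Let $T>2t_1$ be a time of existence, and let $m=100(1+T)$. The supremum $P$ of $\gamma-100R$ up to time $T$ is finite. If it is positive, choose a point of a characteristic where $\gamma=\gamma_*\ge100R+P/2$. Suppose that $\gamma_*$ is large and exceeds a large absolute power of $m$.

Let the majority be $\{R\le\gamma_*\}$, and let $Q=200m\gamma_*$. All labels obey $\gamma\le100R+2\gamma_*$. So $\varrho\lesssim\gamma_*^4$, and \eqref{sup} gives $|F|\le Q^{20}$. Since $f_0\lesssim R^{-N_0}$, the tail contributes $O(Q^{-1000})$ to $F$ and to $\operatorname{div}\cJ$.

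Translate the time $T$ to $m$, and rescale. Let $t_-$ and $t_+$ correspond to the times $0$ and $t_1$. Take $\chi_0=1$ for $s\ge t_+$, and $F^e=0$. Then $F^{\rm far}$ consists of $F^0$, the field of the tail, and fields emitted before $t_1$. It is $O(m^3)$ in the new units. By energy conservation, (H1)--(H3) hold with $\lambda=Cm^6+\log Q$ and any $\eps\ge\eps_1:=Q^{-1/200}$, wherever the spatial origin is placed. Our assumption on $\gamma_*$ gives $\lambda\le1/b_2$ and $b_2m\le t_1$.

Up to time $2t_1$ we have $q\le2m(R+C)$. The labels with $R\ge b_1\gamma_*$ have measure at most $Q^{-10}$. Any other label that reaches $q\ge2b_1Q$ in $\Omega^+$ is $b_1$-accelerated for one of $O(1)$ positions of the origin. By (a), the hypothesis of (b) holds with $\eps_2$.

Now put the origin at the initial position of the chosen particle. After time $2t_1$, its $q$ rises from at most $m\gamma_*/10$ to at least $m\gamma_*/2$. So it is $b_2$-accelerated, which contradicts (b).
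\end{proof}

The lemma bounds $\varrho$ polynomially. Part (i) follows from \eqref{sup} and Theorem \ref{cont}.

\subsection{The exterior region and the dilation flux}

Assume \eqref{field} from now on. Then $|F^0|\lesssim(1+t)^{-1}$ by Kirchhoff's formula.

\begin{lemma}\label{ext}
There is $R_0$ such that $|F|\lesssim(1+t)^{-1}$ in the region $|x|\ge t+R_0$. Characteristics in this region satisfy $t\le R^4$ and $\gamma\le2R$.
\end{lemma}
\begin{proof}
The region contains the past of each of its points. Suppose that $|F|\le2\Lambda/(1+t)$ in it up to some time. A characteristic in the region has $R\ge R_0$ and $\gamma\le R+C\Lambda\log(1+t)$. Along it, $t-|x|$ increases at a rate at least $1/(2\gamma^2)$. If $R_0$ is large in terms of $\Lambda$, this forces $t\le R^4$ and $\gamma\le2R$. Hence $f\lesssim R_0^{-1}(1+t+|x|+|v|)^{-100}$ in the region, and \eqref{crude} gives
\[
(1+t)|F|\le C+C(1+\Lambda)/R_0 .
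\]
Choose $\Lambda$ and then $R_0$ large, and argue by continuity.
\end{proof}

Translate time so that the data are given at $t_0=R_0+1$. Lemma \ref{ext} then covers the region $t-|x|\le1$, and outside that region $t\le\tau^2$. Set $\tau=0$ for $|x|\ge t$. On characteristics, for $t\ge t_0$,
\be\label{early}
\tau\le t_0\quad\Longrightarrow\quad t+|x|\lesssim R^4,\quad\gamma\lesssim R,\quad|F|\lesssim1 .
\ee

Let $|F|_*$ be the size of $F$ in the rest frame of $\bx$. Let $\iota_\bx F$ be the pair formed by contracting the Faraday tensor and its dual with $\bx$. Then $\tau|F|_*\lesssim|\iota_\bx F|$. The components of $\iota_\bx F^0$ solve the wave equation, with data $O(\langle x\rangle^{-1/2})$ and first derivatives $O(\langle x\rangle^{-3/2})$. Kirchhoff's formula gives
\be\label{free}
\tau|F^0|_*\lesssim t^{-1/2}.
\ee

Form $\cJ$ with $F^1=F-F^0$. For $|x|>t$, replace $\bx$ by $(|x|,x)$ in \eqref{J} and put $h=|x|p-x\cdot v$. The current remains causal, and the new divergence term of its field part is nonpositive. The work of $F^1$ cancels as in \eqref{J}. What remains is the change of $h$ due to free motion and to $F^0$. Inside the light cone, with $\beta$ the speed in the rest frame of $\bx$, this change has rate at most
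\[
\big(Ct^{-1/2}\beta-\beta^2/2\big)\dot\tau\lesssim\dot\tau/(1+\tau).
\]
Outside the cone its total is $O(R^8)$, by \eqref{early}. Finally, $\int_{|x|\le3T}\langle x\rangle|F^1(t_0)|^2dx\lesssim\log T$. The divergence theorem gives, for large $T$,
\be\label{flux}
\text{flux of $\cJ$ through $\Sigma$}\lesssim\log T,\qquad\|\operatorname{div}\cJ\|_{L^1(t_0\le t\le T,\ |x|\le2T)}\lesssim\log T,
\ee
where $\Sigma$ is any achronal Lipschitz hypersurface in $\{t_0\le t\le T,\ |x|\le2T\}$.

\subsection{Verifying the local hypotheses}

Let $\bx_c$ be a point at which $\tau=m$ is large. The \emph{patch} at $\bx_c$ is obtained by boosting and rescaling $\bx_c$ to $(1,0)$. In it we take $t_-=0.9$, $t_+=0.99$, $\chi_0=1$ for $s\ge0.95$, and $F^e=F^0$.

\begin{lemma}\label{patch}
Let $\bx_c$ have time coordinate at most $Q^3$, and let the majority contain $\{R\le Q^{1/20}\}$. For $t_0\le\tau\le m$, suppose that $q\lesssim Q+R^{10}$ for all labels and $q+m\le Q/10$ for the majority. Then (H1)--(H3) hold in the patch with $\lambda=(\log Q)^C$, for every admissible $\eps\ge\lambda m^{-1/2}$.
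\end{lemma}
\begin{proof}
Put $L=\log Q$. In the original frame, $\gamma\lesssim Q^3(Q+R^{10})$ throughout the past of the patch. So $|F|\lesssim Q^{41}$ by \eqref{sup}, and the tail contributes $O(Q^{-1000})$ to the field and to $\operatorname{div}\cJ$ in the patch. Hypotheses (H1) and (H2) now follow from \eqref{free} and \eqref{flux}. For (H3) we must estimate the majority sources with $\chi_0<1$.

\step{1} Sources with $\tau\le t_0$, including the extended trajectories.

The radiation field of a source at $\mathbf y$ is annihilated by $\iota_{\bx-\mathbf y}$. So in the original frame, \eqref{early} gives $|\iota_\bx F_\omega|\lesssim R^{10}(t/r^2+1/r)$. We have $r\ge t/2$ unless $R^4\gtrsim t$, and in that case $f$ is negligible. The integral is therefore $O(1/t)$, which corresponds to a field of size $O(1)$ in the patch.

\step{2} The remaining sources.

We use patch units. Let $\tau'\in[t_0/m,0.95]$ be the value of $\tau$ at the source point, and let primes denote quantities in the rest frame of that point. Then
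\[
r\sim1,\qquad r'=\frac{\tau^2-\tau'^2}{2\tau'}\sim\frac1{\tau'},\qquad
\frac{\tau'}{\theta'}\lesssim\tau'\gamma'\lesssim\Gamma,\qquad\gamma'\lesssim1+h .
\]
The measure $d\varsigma=dy/r$ on the cone is invariant, and $d\mu=r'\theta'^2f\,dv'd\varsigma$. Below, $G'$ and $F'$ are formed with $F^1$, and $e'=\int(p'-m)f\,dv'$. Apply \eqref{flux} to the cone. Apply it also to the hyperboloids $\tau'=\text{const}$, and integrate against $d\tau'/\tau'$. Since spacetime volume is $r\phi^2d\varsigma\,dt$ along the curve in (H3), we get
\be\label{farflux}
\int|G'|^2d\varsigma+\int\gamma'd\mu+\int h\,d\mu\lesssim L,\qquad
\int\Big(\int\phi^2(|F'|^2+e')\,d\varsigma+\int\frac{\phi^2\gamma'}{\theta'^2}d\mu\Big)dt\lesssim L^2 .
\ee

The quantity $|E^R|/r$ is Lorentz invariant, so $|E^R|\lesssim\tau'^2g'/(p'\theta'^4)$. Consider first the part of $g'$ due to $F^1$. By \eqref{ps}, each of the $O(L^2)$ dyadic pairs $(p',\theta')$ contributes to $\int\phi|E^R|\,d\mu$ at most a constant times
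\[
\int\Big(\Gamma\,|G'|\cdot\phi\sqrt{e'}+\phi|F'|\cdot\theta'\sqrt{e_{p',\theta'}}\Big)d\varsigma .
\]
Since $\int\theta'^2e_{p',\theta'}d\varsigma\lesssim\int h\,d\mu$, this is $O(L^C\Gamma)$ in $L^2_t$ by \eqref{farflux}.

Next, $|F^0|_*\lesssim m^{1/2}\tau'^{-3/2}$ at the source, and $m\tau'\ge1$. So the part of $E^R$ due to $F^0$ is $O(\tau'\gamma'/\theta'^2)$. The boost to the primed frame has Lorentz factor at most $1/\tau'$, so $E^C$ obeys the same bound. By Cauchy--Schwarz,
\[
\Big(\int\frac{\phi\tau'\gamma'}{\theta'^2}d\mu\Big)^2\lesssim\Gamma^2\int\gamma'd\mu\int\frac{\phi^2\gamma'}{\theta'^2}d\mu .
\]
Finally, $n\cdot E^C=(r'\gamma'\theta'^2)^{-2}\lesssim\Gamma\gamma'$.

Altogether, $\int(\phi|E_\omega|+|n\cdot E_\omega|)\,d\mu$ is $O(L^C\Gamma)$ in $L^2_t$. As $\phi\gtrsim1/\Gamma$, both bounds in (H3) follow.
\end{proof}

\subsection{Decay of the relative momentum}

\begin{lemma}\label{qdecay}
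There is an absolute $\delta>0$ such that $q\lesssim R^{10}+\tau^{1-\delta}$ on all characteristics, for $\tau\ge t_0$.
\end{lemma}
\begin{proof}
We have $q\le2t\gamma$. So Lemmas \ref{poly} and \ref{ext} give a constant $C_*$ and an absolute $C_2\ge1$ such that
\be\label{apriori}
q\le\tfrac12C_*R^{10}+C\tau^{C_2},\qquad\text{and}\quad q\le\tfrac12C_*R^{10}\ \text{ if }t-|x|\le1 .
\ee
Put $\delta=1/(1000C_2C_0^2)$, and suppose that the lemma fails. For some arbitrarily large $\Lambda$ there is then a point of a characteristic, with $\tau=\tau_*$ and $q=q_*\ge C_*R^{10}+\Lambda\tau_*^{1-\delta}$, such that all labels satisfy
\be\label{record}
q\le C_*R^{10}+2\Lambda\tau^{1-\delta}\qquad(t_0\le\tau\le\tau_*).
\ee
Let $Q=100(q_*+\tau_*)$, and let the majority be $\{C_*R^{10}\le q_*\}$. By \eqref{apriori}, the chosen point has $t\le\tau_*^2$, and $Q^{1-\delta}\lesssim q_*\le Q\lesssim\tau_*^{C_2}$. Put
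\[
\tau_1=Q^{1/(2C_2)},\qquad\eps_1=Q^{-1/(200C_2)} .
\]
Every patch used below has $b_1^2\tau_1\le m\le\tau_*$, and its centre has $t\lesssim Q^2$. So Lemma \ref{patch} applies to it.

\step{1} Choice of a patch.

By \eqref{apriori}, the chosen particle has $q\le2q_*/3$ when $\tau=\tau_1$. Cut its trajectory between $\tau_1$ and $\tau_*$ into $O(\log Q)$ arcs. We choose them so that each arc lies in $\{0.995\le t\le1\}$ in the patch at its upper endpoint. On part of one arc, $q$ exceeds $2q_*/3$ and gains $\gtrsim q_*/\log Q$. By the choice of $\delta$, the particle is $b_2$-accelerated in that patch. Call its centre $\bx_c$, and let $\tau_c\in[\tau_1,\tau_*]$ be the value of $\tau$ there.

\step{2} Counting the labels that reach $q\ge\eps_2Q$ in $\Omega^+$.

The labels with $C_*R^{10}\ge b_1Q/2$ have measure at most $Q^{-10}$. By \eqref{record}, the others have $q\le b_1Q$ when $\tau=b_1^2\tau_c$. So their $q$ must rise from $b_1Q$ to $2b_1Q$ within the set $\mathcal K$ of points in the past of $\Omega^+$ with $\tau\ge b_1^2\tau_c$.

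Use the coordinates $(\log\tau,\bx/\tau)\in\R\times\mathbb H^3$. Then $\mathcal K$ lies in an interval of length $O(\log Q)$ times a ball of volume $O(b_1^{-4})$. The patch at $\bx_c$ covers the points of $\mathcal K$ with $\tau\ge0.999\tau_c$. Cover the others by patches centred on a fine net in $\{\tau\le\tau_c\}$. This gives at most $b_1^{-5}$ patches, and each causal curve in $\mathcal K$ splits into $O(\log Q)$ arcs, each lying in $\Omega_{1/1000}$ for one of them.

Every label being counted is therefore $b_1$-accelerated in one of these patches. By (a), the total measure is at most $b_1^5/Q+Q^{-10}\le\eps_2/Q$. Now (b) contradicts Step 1.
\end{proof}

\subsection{Decay of the field}

Let $\tau_R=\max(t_0,R^{10})$. While $\tau\le\tau_R$, Lemmas \ref{ext} and \ref{qdecay} give $t\lesssim R^{20}$ and $\gamma\lesssim R^{10}$. At $\tau=\tau_R$ we have $t/\tau\lesssim R^{10}$.

For $\tau\ge\tau_R$, the point $\bx/\tau\in\mathbb H^3$ moves with speed at most $q/\tau^2$ with respect to $\tau$. Its distance from the four-velocity is at most $q/\tau$. By Lemma \ref{qdecay}, both points are within $O((\tau_R/\tau)^\delta)$ of a common limit. In particular $t/\tau+\gamma\lesssim R^{10}$, and \eqref{char} follows.

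Let $\rho_R$ be the density of the labels of dyadic size $R$. By \eqref{char} and \eqref{vol}, $\rho_R\lesssim R^{-N_0/2}t^{-3\delta}$. This gives the second bound in \eqref{decay}.

For the field, Lemma \ref{ext} lets us assume that $|x|\le t$ and that $t$ is large. At source times $s\gg R^{20}$ we have $h\gtrsim R^{-20}s|\hat v-y/s|^2$ and $\theta^2\gtrsim R^{-20}$. So on the part $s\ge t/2$ of the cone, \eqref{flux} and the usual interpolation give
\[
\int\rho_R^{5/3}dy\lesssim t^{-1}\log t .
\]
If $t\lesssim R^{20}$, this bound follows from the pointwise one. Now use
$\int\rho_Rr^{-2}dy\lesssim\|\rho_R\|_\infty^{4/9}\|\rho_R\|_{5/3}^{5/9}$
and sum over $R$. Since $\int\varrho\,dy\lesssim1$ on the whole cone, we obtain
\[
\int_{s\ge t/2}\frac\varrho{r^2}\,dy\lesssim t^{-1/3-\delta},\qquad\int_{s\ge t/2}\frac\varrho r\,dy\lesssim t^{-1/6}.
\]
Then \eqref{crude} yields
\[
\|F(t)\|_\infty\lesssim t^{-1/3-\delta}+t^{-1/6}\sup_{t/2\le s\le t}\|F(s)\|_\infty+t^{-1}\sup_{s\le t}\|F(s)\|_\infty .
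\]
For large $t$, the last two terms are absorbed in $\sup_{s\le t}s^{1/3+\delta}\|F(s)\|_\infty$. This proves Theorem \ref{main}, given Proposition \ref{local}.

\section{Singular weighted space-time estimates}

From now on we work in the local setting of section \ref{outline}, with $Q$ large. Put
\[
L=\log Q,\qquad\vt_0=Q^{-11/20},\qquad z_p=Q/p,\qquad[y]=(|y|^2+Q^{-30})^{1/2}.
\]
For $0<b\le1/\lambda$, the notation $X\lesssim_bY$ means $X\le b^{-C}Y$. It absorbs constants and powers of $L$ and $\lambda$. In $\Omega^+$,
\be\label{qfacts}
q\sim p|\hat v-x/t|,\quad p\sim m+q,\quad h\sim q^2/p,\quad|\nabla_vq|\lesssim1,\quad|\nabla_{t,x}q|\lesssim p .
\ee
By (H2), $|F^1|^2+\int hf\,dv$ has integral $O(\lambda)$ on time slices. The same holds on cones for $|G^1|^2+\int h\theta^2f\,dv$. We write $G^1$ and $g^1$ for the quantities formed with $F^1$.

\subsection{The modified momentum}

Let $(X,V)$ be a majority characteristic in $\Omega$, the receiver, with velocity $a$ and energy $w$. Fix a smooth $\chi_1$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $k=p\theta$ and
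\[
K=\frac1{r\phi^2}\mathcal L\Big(\frac{n-u}{\theta^2}\Big),\qquad
\chi=\chi_0(s)\,\chi_1\Big(\frac{20\theta^2}{\phi^2}\Big)\chi_1\Big(\frac{k^3r^2}{wQ^{-5/9}}\Big),\qquad
W=V-\int\chi K\,d\mu .
\]
Sort the sources with $s\ge t_-$ into \emph{bins} by the dyadic sizes of $p,r,\theta,\phi$. Let $\rho$ be the density of a bin, and put $\varpi=\max(\theta,\phi)$ and
\[
\sT=\frac\varpi{r^2\theta}\int\rho\,dy,\qquad\sS=\frac\phi{rp\theta^2}\int g\rho\,dy .
\]
Let $K^{\rm ext}$ be the size of the force due to $F^{\rm far}+F^e$.

\begin{lemma}\label{mod}
We have $|V-W|\lesssim L^3Q^{-5/9}w\ll\vt_0w$, and
\begin{align}
|\dot V|&\lesssim K^{\rm ext}+\textstyle\sum(m^2k^{-2}\sT+\sS),\label{Vdot}\\
|\dot W|&\lesssim K^{\rm ext}+\textstyle\sum m^2k^{-2}\sT+\lambda\sum'\sT+\sum''\sS+L^3Q^{-5/9}|\dot V|,\label{Wdot}\\
|\dot W|&\lesssim|\dot V|+\textstyle\sum'(\lambda\sT+\sS).\label{Wcrude}
\end{align}
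Here $\sum'$ involves only sources with $\theta^2\le\phi^2/10$ and $k^3r^2\lesssim wQ^{-5/9}$. The sum $\sum''$ involves only bins with $\theta\gtrsim\phi$ or $k^3r^2\gtrsim wQ^{-5/9}$.
\end{lemma}
\begin{proof}
Since $|a\cdot(n-u)|\lesssim\theta\varpi$, we have $|\mathcal L(n-u)|\lesssim\theta\varpi$. With \eqref{acc}, this gives \eqref{Vdot}.

On the support of $\chi$,
\[
K=\frac1{r\theta^2}\Big(n-u+\frac{a\cdot(n-u)}{\phi^2}n\Big)=O\Big(\frac1{r\theta\phi}\Big).
\]
A bin has measure $\lesssim\theta^2\cdot p^3\theta^2\cdot r^3\phi^2$, so it contributes $O(k^3r^2)$ to $V-W$. The sum over $r$ is geometric, and there are $O(L^3)$ triples $(p,\theta,\phi)$. This bounds $V-W$.

Almost every source avoids the receiver's trajectory. Differentiate $\chi K$ in $t$ for such a source, using $\dot s=\phi^2/\theta^2$. There are three kinds of terms.

\emph{Source momentum.} By the definition of $K$, we have $\dot s\,\partial_uK\,\dot u=\mathcal LE^R$. This cancels the fraction $\chi$ of the radiation force. What is left of that force lies in the bins of $\sum''$. So does the term in which the derivative falls on $\chi$, and by \eqref{acc} this term has size
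\[
|K|\,\dot s\,\big(|n\cdot\dot u|/\theta^2+|\dot p|/p\big)\lesssim\phi g/(rp\theta^4).
\]

\emph{Geometry.} We have $|\dot r|\lesssim\phi^2/\theta^2$ and $|\dot n|\lesssim\phi^2/(r\theta)$. The tangential gradient of $\chi K$ in $n$ is $O(1/(r\theta^2\phi))$. So the derivatives in $s,r,n$ are $O(\lambda\phi/(r^2\theta^3))$, which gives $\lambda\sum'\sT$.

\emph{Receiver momentum.} We have $|\dot a|\lesssim|\dot V|/w$ and $|n\cdot\dot a|\lesssim\phi|\dot V|/w$. So these terms are $O(|\dot V|/(wr\theta\phi^2))$, and each bin contributes $O(k^3r^2|\dot V|/w)$.

All the terms are integrable, and \eqref{Wdot} and \eqref{Wcrude} follow.
\end{proof}

Let $\bar\sT$ and $\bar\sS$ be the functions of $(t,x)$ obtained from $\sT$ and $\sS$ by dropping the factors $\varpi,\phi$ and the restriction on $\phi$. Then
\be\label{majorant}
\bar\sT^2\lesssim\frac{p^2}r\int e_{p,\theta}\,dy,\qquad
\bar\sS^2\lesssim\frac{\lambda^C}{r^2}\int\big(\theta^{-2}e_{p,\theta}+|F^1|^2\big)dy,
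\ee
with both integrals over the part $|x-y|\sim r$ of the cone. These follow from Cauchy--Schwarz and \eqref{ps}. In $\bar\sS$, we use the cone flux of $G^1$ for the term $|G^1|$, and the bound $\int\rho_{p,\theta}^2dy\lesssim\lambda p^2$ for the term $\theta^2|F^1|$. For $F^e$ we use
\[
m^{1/2}\int\rho_{p,\theta}\,dy\lesssim\lambda k\Big(\int e_{p,\theta}\,dy\Big)^{1/2}.
\]
If $p\gg m$, this comes from the cone flux. If $p\sim m$, it comes from $\int\rho\lesssim(\int\rho)^{5/6}\lesssim(\int\rho^{5/3})^{1/2}$. A given source radiates into a solid angle $O(\theta^2)$ of its bin. So integration of \eqref{majorant} gives
\be\label{L2}
\|\bar\sT\|_{L^2(\Omega)}\lesssim\lambda^Crk,\qquad\|\bar\sS\|_{L^2(\Omega)}\lesssim\lambda^Cr^{1/2}.
\ee

For $p\in\{m,2m,4m,\dots\}$ with $p\le Q$, let $\cR_p(b)$ be the set of $(t,x,v)$ with $(t,x)\in\Omega_b$, energy in $[p,2p)$, and $q\ge bm$. Define
\[
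J_p(b)=\int d\mu\int|\dot W|\mathbf 1_{\cR_p(b)}\,dt,\qquad A(b)=1+\max_pJ_p(b)/z_p^2 .
\]
Consider the labels that cross a given slice or backward cone in $\Omega^+$ with energy in $[p,2p)$ and $q\ge bm$. Let $\cE_p(b)$ be $p$ times their measure, maximized over slices and cones. By (H2), $\cE_p(b)\lesssim_b1$.

The density of $\cR_w(b)$ has $L^1$ norm $\lesssim_b1/w$ and $L^2$ norm $\lesssim_bw$. In $\sum'$ we have $rk\lesssim w^{1/3}$. Hence \eqref{Wcrude}, \eqref{L2} and (H1) give
\be\label{trivial}
J_w(b)\lesssim_bw^{4/3}.
\ee

\subsection{The estimate for fast particles}

Let $Q^{-1/50}\le b\le1/\lambda$. A \emph{piece} of level $w$ and margin $b$ is a time interval $I$ on a characteristic that starts in the closure of $\cR_w(b)$ and satisfies
\[
|I|+w^{-1}\int_I|\dot W|\,dt\le b^3 .
\]
On a piece, $V$ changes by $O(b^3w)$. So the particle stays in the sets $\cR_{w'}(b/2)$ with $w'\sim w$. Here and below, this notation for levels means $w/4\le w'\le4w$.

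A \emph{test family} consists of a measure $\pi$ on labels and, for each label, a union $\cI$ of $N$ disjoint pieces. We require $\pi\{t\in\cI\}\lesssim_b1$ for all $t$, and put $\sN=1+\int N\,d\pi$. We use two test families.
\begin{itemize}
\item A \emph{single piece}, with $\pi$ a unit mass and $\sN=2$.
\item The \emph{full family}, with $\pi=w\mu$. The times spent in $\cR_w(b)$ are covered by successive pieces, each as long as possible.
\end{itemize}
In the full family, each piece either attains equality in its defining condition or ends at $t=1$. Therefore
\be\label{Nbound}
\sN\lesssim_b1+\sum_{w'\sim w}J_{w'}(b/2)\lesssim_b\min\big(z_w^2A(b/2),\,w^{4/3}\big),\qquad
wJ_w(b)\le\int d\pi\int_\cI|\dot W|\,dt .
\ee
For a test family and $Q^{-1/10}\le\eta\le b$, put
\[
D_p(\eta)=Q^{-2/15}+\sum_{p'\sim p}\big(\sN\,\cE_{p'}(\eta/2)+J_{p'}(\eta/2)\big).
\]

\begin{lemma}\label{mor}
We have
\[
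\int d\pi\int_\cI dt\iint_{\cR_p(\eta)}\frac{p\,(|\hat v-a|+\vt_0)^2}{[x-X(t)]}\,f\,dx\,dv\lesssim_\eta D_p(\eta).
\]
\end{lemma}
\begin{proof}
Let $\nu=1/L$, so that $[y]^\nu\sim1$ for $|y|\lesssim1$. The Hessian of $\Psi=[y]^{1+\nu}$ lies between $c\nu/[y]$ and $C/[y]$.

Let $\tilde u$ and $\tilde a$ be the velocities associated with the modified momenta of the source and the receiver. They differ from $u$ and $a$ by at most $\vt_0$. Let $\zeta$ be a cutoff evaluated at the position and modified momentum of the source. By \eqref{qfacts}, we can arrange three properties. It equals $1$ when the source is in $\cR_p(\eta)$. It vanishes unless the source is in some $\cR_{p'}(\eta/2)$ with $p'\sim p$. Finally, $|\dot\zeta|\lesssim_\eta1+|\dot W|/p$.

Let $y$ be the position of the source minus $X(t)$. Differentiate $p\zeta\,(\tilde u-\tilde a)\cdot\nabla\Psi(y)$, and integrate over a piece, over $\mu$ and over $\pi$. The endpoint terms and the terms with $\dot\zeta$, $\dot{\tilde u}$ or $\dot{\tilde a}$ are $\lesssim_\eta D_p(\eta)$. The remaining term is at least
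\[
p\zeta\big(c\nu|u-a|^2-C\vt_0|u-a|\big)/[y].
\]
This controls the integrand of the lemma, except where $|u-a|\lesssim L\vt_0$. By \eqref{vol}, those sources have density $\lesssim_\eta p^3\vt_0^2$, and their mass is $\lesssim_\eta1/p$. Since $\int\rho/|y|\lesssim\|\rho\|_\infty^{1/3}\|\rho\|_1^{2/3}$, they contribute $\lesssim_\eta(p\vt_0^2)^{4/3}\le Q^{-2/15}$.
\end{proof}

\subsection{The estimate for slow particles}

Put $b'=b/\lambda^2$, and call a particle \emph{slow} if $q\le b'm$. Let $e^{\rm sl}$ be the integral of $hf$ over the slow momenta. For a test family, write
\[
\|U\|_X^2=\int d\pi\int_\cI dt\int_{B_{1/4}}\frac{|U(t,x)|^2}{[x-X(t)]}\,dx .
\]

\begin{lemma}\label{slow}
We have $\Phi:=\|\sqrt{e^{\rm sl}}\|_X^2\lesssim_b\Gamma^2\big(\sN+A(b'/4)\big)$.
\end{lemma}
\begin{proof}
Denote the right side by $\Theta$. Note that $D_p(b'/2)\lesssim_b\sN+z_p^2A(b'/4)\le\Theta$.

\step{1} The energy flux past the receiver.

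On a piece, $|X/t-a|\gtrsim b$, and this vector varies by $O(b^3)$. Let $\mathbf e$ be its initial direction. With $y=x-X(t)$ and $\nu=1/L$, put $\Psi=(\mathbf e\cdot y)[y]^{\nu-1}$. Then $|\Psi|\lesssim1$, $|\nabla\Psi|\lesssim1/[y]$ and $\mathbf e\cdot\nabla\Psi\gtrsim\nu/[y]$. Hence
\[
\big(\partial_t+(x/t)\cdot\nabla\big)\Psi\ge c\nu b/[y]-C .
\]
Let $\chi_b$ be a cutoff equal to $1$ on $\Omega_{b/4}$ and supported in $\Omega_{b/8}$. By (H2), the integral of $\chi_b\,\cJ^\alpha\partial_\alpha\Psi$ over the family is $\lesssim_b\sN$ in absolute value. Split the particles with a smooth cutoff $\zeta$ that vanishes for $q\le b'm$ and equals $1$ for $q\ge2b'm$.

The particles weighted by $1-\zeta$ have $|\hat v-x/t|\lesssim b'\ll\nu b$. They contribute at least $c\nu b\,e^{\rm sl}/[y]$, up to an integrable error.

The other particles contribute $\int d\mu\int\chi_b\zeta h\,\frac d{dt}\Psi\,dt$. Evaluate $\zeta h$ at the modified momentum instead of the true one. The error in the integrand is $\lesssim_bp\vt_0|u-a|/[y]$, and Lemma \ref{mor} controls it. Then integrate by parts in time. The total is $\lesssim_b\sum_pD_p(b'/2)\lesssim_b\Theta$.

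For the field part of $\cJ$, put $B_*=B^1-(x/t)\times E^1$. When $B_*=0$, the field is purely electric in the rest frame of $\bx$, and the current is parallel to $\bx$. So its spatial part differs from $x/t$ times its time component by $O(|F^1||B_*|)$. Its contribution is at least
\[
\big(c\nu b|F^1|^2-C|F^1||B_*|\big)/[y]-C|F^1|^2 .
\]
We conclude that
\be\label{mach}
\Phi\lesssim_b\Theta+\|B_*\|_X^2 .
\ee

\step{2} The far field and the radiation field.

The region $|x-X|\ge b/(10\Gamma)$ contributes $\lesssim_b\Gamma$ to $\|B_*\|_X^2$, by (H2). In the remaining region we use (H3). Applied to translates of the pieces, it bounds the contribution of $F^{\rm far}$ by $\lesssim_b\sN\Gamma^2$.

The radiation field is bounded by $\sum\bar\sS$. The average of $1/[x-X]$ over any sphere of radius $r$ is $O(1/[r])$. So \eqref{majorant} gives $\|\bar\sS\|_X^2\lesssim_b\Gamma^2r/[r]$, and the sum over bins is acceptable.

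\step{3} The Coulomb field.

For a single source, $n\times E^C=u\times E^C$. So its contribution to $B_*$ is $O(|u-x/t||E^C|)$, and $|u-x/t|\lesssim q/p+r$. For a class of sources with energy $\sim p$ and density $\rho$, put
\[
U_r=r^{-2}\int_{|x-y|\sim r}\int\mathsf c\,f\,dv\,dy,\qquad\mathsf c=\frac1{\gamma^2\theta^3}.
\]
Let $\mathsf n$ bound the measure of the class on slices and cones. Let $Z$ be a bound, uniform in $r$, for
\[
\int d\pi\int_\cI dt\int\frac{\rho^2(t-r,y)}{r+[y-X(t)]}\,dy .
\]
Summation over the caps $\theta\gtrsim1/\gamma$ shows that, for every vector $z$,
\[
\int_{\mathbb S^2}\frac{\mathsf c\,dn}{[z+rn]}\lesssim\frac1r,\qquad
\int_{\mathbb S^2}\frac{\mathsf c^2dn}{[z+rn]}\lesssim\frac\gamma{r+[z]} .
\]
Combine the first bound with $U_r\lesssim\gamma^3\mathsf n/r^2$, and the second with $U_r^2\lesssim r^{-1}\int\rho\int\mathsf c^2f\,dv\,dy$. This gives
\be\label{coul}
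\|U_r\|_X^2\lesssim_b\min\big(\gamma^3\mathsf n^2/r^2,\ \gamma r^2Z\big)\le\gamma^2\mathsf n\sqrt Z .
\ee

To bound $Z$, note that $r+[y-X(t)]\gtrsim[y-X(t-r)]$. The times $t\in\cI$ with $t-r\notin\cI$ have measure at most $rN$. At those times we bound the weight by $1/r$ and use the energy.

For the class of level $p$ with $q\ge b'm$, \eqref{vol} gives $\rho^2\lesssim p^3\int|\hat v-a|^2f\,dv$. So by Lemma \ref{mor} we may take $\mathsf n\lesssim_b1/p$ and $Z\lesssim_bp^2(D_p(b')+\sN)$. Since $\gamma z_p=\Gamma$, the bound \eqref{coul} is $\lesssim_b\Theta$.

For the slow class with $q\sim\beta m$, we have $\rho^2\lesssim\beta m^2e^{\rm sl}$. So $\mathsf n\lesssim_b1/(\beta^2m)$ and $Z\lesssim_b\beta m^2(\Phi+\sN)$. Thus
\[
\|\beta U_r\|_X^2\lesssim_b\beta^{1/2}(\Phi+\sN)^{1/2},
\]
which we can sum over dyadic $\beta$. For all slow sources together, $\mathsf n\lesssim1$ gives $\|rU_r\|_X^2\lesssim_b1$. The second term of the minimum in \eqref{coul} shows that only $O(L)$ values of $r$ matter.

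Now \eqref{mach} reads $\Phi\lesssim_b\Theta+\Phi^{1/2}$, and the lemma follows.
\end{proof}

\section{Proof of Proposition \ref{local}}\label{proofloc}

\subsection{The estimate of the impulse}

Let $\rho_w$ be the density of the particles in the sets $\cR_{w'}(b/2)$ with $w'\sim w$. Write $\|\rho_w\|$ for its space-time $L^2$ norm.

\begin{lemma}\label{master}
Let $w\ge Q^{7/12}$ and $Q^{-1/10}\le\eta\le b'$. Consider a test family of level $w$ and margin $b$ with $\sN\lesssim_bw^{4/3}$, and put $D_p=D_p(\eta)$. Then
\be\label{masterest}
\begin{split}
\int d\pi\int_\cI|\dot W|\,dt\le{}&b^{-C}\eta^{1/2}Q\big(\sN+A(b'/4)\big)^{1/2}\\
&+\eta^{-C}\sum_pp\Big(\kappa_p\big(D_p^{1/2}+z_w^{1/2}D_p^{1/4}\big)+\eps\big(D_p+\sN+z_w^2\big)^{1/2}\Big)
\end{split}
\ee
with $\kappa_p=1$. For the full family one may take $\kappa_p=\min\big(1,(w\|\rho_w\|)^{1/2}/p\big)^c$.
\end{lemma}
\begin{proof}
Call a quantity an \emph{error} if the terms with the factor $\eps$ bound it. By (H1), (H3) and Cauchy--Schwarz, $K^{\rm ext}$ contributes $\lesssim_b\eps Q\sN^{1/2}$, which is an error. So is $\sN$ itself, since $\sN\lesssim_bw^{2/3}\sN^{1/2}$. The bins with $r\le Q^{-10}$ contribute errors by the first bound in \eqref{ps}. Only $L^C$ bins remain.

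Let $T$ be the integral of $\sT$ over the family. Let $S$ and $S^e$ be the integrals of the parts of $\sS$ due to $F^1$ and $F^e$. Norms in this proof are in $L^2(d\pi\,dt\,dy)$ over a bin. For each label, the source times lie in a set of measure at most $|\cI|+2rN$. Using $ds\,dy=\phi^2dt\,dy$, we get
\be\label{gnorm}
\|\phi g^1\|^2\lesssim_b\phi^2+\theta^4(1+r\sN).
\ee

\step{1} Sources with $q<\eta m$.

Here $p\sim m$ and $\theta\sim1$. Also $\rho\lesssim\eta^3m^3$ and $\rho^2\lesssim\eta m^2e^{\rm sl}$. Put $\Phi'=\Phi+\sN$. The source lies within $O(r)$ of $X(s)$, and the source times outside $\cI$ have measure $O(rN)$. Therefore
\[
\|\rho\|^2\lesssim_b\min\big(\eta m^2r\phi^{-2}\Phi',\ \eta^6m^6r^3\phi^2,\ m^2\big).
\]
The last bound is the cone flux. The first bound gives
\[
S^e\lesssim T\lesssim_br^{-2}(r^3\phi^2)^{1/2}\|\rho\|\lesssim_bm(\eta\Phi')^{1/2}.
\]
Next, $S\lesssim_b(1+r\sN)^{1/2}\|\rho\|/(rm)$. If $r\sN\le1$, the geometric mean of the first two bounds gives $S\lesssim_b\eta^{7/4}m\Phi'^{1/4}$. Otherwise the third gives $S\lesssim_b\sN$. By Lemma \ref{slow}, these sources contribute the first term of \eqref{masterest} and an error.

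\step{2} The energy in a bin.

For the sources with $q\ge\eta m$, split each bin further by the dyadic size $\vt$ of $|u-a|+\vt_0$. Put
\[
M=p\phi^2\int d\pi\int_\cI dt\int\rho\,dy,\qquad\bar\phi=\phi+\vt_0,\qquad j=\min(1,\vt p^2/m^2).
\]
We claim that
\begin{align}
M&\lesssim_\eta\min(1+r\sN,\ \phi^2/\theta^2),\label{M1}\\
M&\lesssim_\eta p^4r^3\phi^2\min(\theta,\phi)^2\vt^2j,\label{M2}\\
M&\lesssim_\eta r\bar\phi D_p/\vt^2 .\label{M3}
\end{align}
The two bounds in \eqref{M1} are the energy on slices and on cones. For \eqref{M2}, integrate first over $n$, which lies in a cap of radius $O(\min(\theta,\phi))$, and then use \eqref{vol}.

For \eqref{M3}, let $\Delta=\min(\vt,\bar\phi)$. Call $t\in\cI$ \emph{good} if $[t-2r,t]$ lies in one piece and the modified velocity $\tilde a$ has variation at most $\Delta/100$ on it. The bad times, and their source times, have measure $O(rN/\Delta)$. As in \eqref{M1}, they contribute at most a constant times
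\[
\frac{r\sN\,\cE_p(\eta)}\Delta\min\Big(1,\frac{\phi^2}{\theta^2}\Big)\lesssim\frac{r\bar\phi D_p}{\vt^2}.
\]
Here we used that $\theta\gtrsim\vt$ whenever $\vt\gg\bar\phi$. At a good time,
\[
|y-X(s)|\le\int_s^t|n-a(t')|\,dt'\lesssim r\bar\phi,\qquad|u-a(s)|+\vt_0\gtrsim\vt .
\]
Lemma \ref{mor} now gives \eqref{M3}. The geometric mean of \eqref{M2} and \eqref{M3} is
\be\label{M4}
M\lesssim_\eta p^2r^2\phi\min(\theta,\phi)(j\bar\phi D_p)^{1/2}.
\ee

\step{3} The force from a bin.

Put $\upsilon=\min(\theta,\vt)$, so that $\rho\lesssim p^3\upsilon^2$. By \eqref{M4} and (H1),
\be\label{Tbound}
T\sim\frac{\varpi M}{r^2k\phi^2}\lesssim_\eta p\,(j\bar\phi D_p)^{1/2},\qquad
S^e\lesssim\frac{\eps mM}{rk^2\phi}\lesssim_\eta\eps pD_p^{1/2}.
\ee
By \eqref{gnorm} and Cauchy--Schwarz, $S\lesssim_\eta S_0+\sN$, where
\be\label{Sbound}
S_0=\frac{\varpi\upsilon M^{1/2}}{r\theta^2\phi}\lesssim_\eta\frac\upsilon\theta\Big(\frac\varpi\theta\Big)^{1/2}p\,(\bar\phi D_p)^{1/4}.
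\ee
The term $\sN$ comes from $r\sN\ge1$ in \eqref{gnorm}, together with the second bound in \eqref{M1}.

Since $\varpi/\theta\lesssim Q$, \eqref{Vdot} shows that the integral of $|\dot V|$ obeys \eqref{masterest} with $\kappa_p=1$ and an additional term $\eta^{-C}\sum_pQ^{1/2}pD_p^{1/4}$. The factor $L^3Q^{-5/9}$ therefore makes the last term of \eqref{Wdot} negligible in \eqref{masterest}.

Now consider the bins of $\sum''$ with $\phi\ge Cz_w\theta$, where $C$ is large. They have $k^3r^2\gtrsim\Lambda:=wQ^{-5/9}\ge Q^{1/36}$. Also $\phi\gg m/w$. Since $2\phi^2=|n-a|^2+1-|a|^2$, it follows that $|u-a|\sim\phi$ and $\vt\sim\bar\phi$. Moreover $S_0\lesssim pM^{1/2}/(rk)$.

If $r\sN\ge1$, then \eqref{M1} gives $S_0\lesssim_\eta p\sN^{1/2}\Lambda^{-1/3}$, an error. Otherwise \eqref{M3}, \eqref{M1} and \eqref{Sbound} give, in this order,
\[
\frac{S_0}p\lesssim_\eta\min\Big(\frac{D_p^{1/2}}{k(r\bar\phi)^{1/2}},\ \frac1{kr},\ \bar\phi^{3/4}\Big(\frac pk\Big)^{1/2}D_p^{1/4}\Big).
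\]
The geometric mean with weights $6/17$, $7/17$, $4/17$ is
\[
\big(p^2D_p^4(k^3r^2)^{-5}\big)^{1/17}\lesssim Q^{-2/153}(z_w^5D_p^4)^{1/17}\lesssim\eps(D_p+z_w^2)^{1/2}.
\]
So these bins also contribute errors.

The remaining terms of \eqref{Wdot} are $m^2k^{-2}T$, the terms $T$ of $\sum'$, and the terms $S$ with $\varpi/\theta\lesssim z_w$. By \eqref{Tbound} and \eqref{Sbound}, they satisfy \eqref{masterest} with $\kappa_p=1$.

\step{4} The gain for the full family.

Put $H_p=D_p^{1/2}+z_w^{1/2}D_p^{1/4}$. We first note a gain at small angles. If $\theta\gtrsim\phi$, then $m^2k^{-2}j^{1/2}$ and $\upsilon/\theta$ are both $O(\vt^{1/2}/\phi)$. If $\theta^2\le\phi^2/10$, then $\vt\ge\phi^2-\theta^2$ up to a constant, so $\vt^{1/2}/\phi\gtrsim1$. Also $\bar\phi\lesssim\phi^{1/2}$. Up to an error, each remaining term is therefore
\be\label{g1}
\lesssim_\eta\phi^{1/8}\min(1,\vt^{1/2}/\phi)\,pH_p\lesssim(\phi\vt)^{1/32}pH_p .
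\ee
On the other hand, \eqref{M3} and \eqref{L2}, with $\pi=w\mu$, give
\[
T\lesssim_\eta\min\Big(\frac{D_p}{rk\phi^2\vt^2},\ w\|\rho_w\|rk\Big),\qquad
S\lesssim_\eta\sN+\min\Big(\frac{z_wD_p^{1/2}}{\phi\vt r^{1/2}},\ w\|\rho_w\|r^{1/2}\Big).
\]
Taking geometric means, each remaining term is $\lesssim_\eta(\phi\vt)^{-1}(w\|\rho_w\|)^{1/2}H_p$, up to an error. Interpolating with \eqref{g1} removes $\phi\vt$ and gives the factor $\kappa_p$.
\end{proof}

\subsection{The iteration}

We show that, for every $b\le1/\lambda$ and every level $w$,
\be\label{goal}
J_w(b)\lesssim_b\eps^cz_w^2 .
\ee
If $w<Q^{7/12}$, this follows from \eqref{trivial}, since $w^{4/3}\le Q^{-1/18}z_w^2$. If $b<Q^{-1/100}$, all the estimates below follow from \eqref{trivial} and $\|\rho_w\|\lesssim_bw$. In the other cases we apply Lemma \ref{master} to the full family and use \eqref{Nbound}.

\step{1} A first bound.

Take $\eta=b'$, and write $A=A(b/\lambda^3)$. Then $D_p+\sN\lesssim_bA(z_p^2+z_w^2)$. So \eqref{masterest} gives $wJ_w(b)\lesssim_bA^{1/2}Qz_w$, that is,
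\[
A(b)\le b^{-C}A(b/\lambda^3)^{1/2}.
\]
Iterate this inequality, and use \eqref{trivial} to bound the last factor. Since $\sum_ii2^{-i}<\infty$, we obtain $A(b)\lesssim_b1$.

\step{2} A gain at low levels.

Now $D_p+\sN\lesssim_\eta z_p^2+z_w^2$ and $\kappa_p\lesssim_\eta\min(1,w/p)^c$. Hence
\[
J_w(b)\le z_w^2\big(b^{-C}\eta^{1/2}+\eta^{-C}(z_w^{-c}+\eps)\big).
\]
Choose $\eta=b^3\max(z_w^{-1},\eps)^{c'}$ with $c'$ small. With a new $c$,
\be\label{low}
J_w(b)\lesssim_bz_w^2(z_w^{-c}+\eps^c).
\ee

\step{3} Velocity averaging.

We claim that
\be\label{avg}
\|\rho_w\|\lesssim_bz_ww^{5/6}.
\ee
The layer $1-t\le2/w$ contributes $\lesssim_bw^{1/2}$. For the rest, let $\zeta$ be a cutoff equal to $1$ on the relevant part of phase space. We take it to vanish for $1-t\le1/w$, and to be supported in the sets $\cR_{w'}(b/4)$ with $w'$ comparable to $w$. Let $\rho=\int\zeta f\,dv$ and $\ell=w^{-5/3}$.

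In the variable $v'=v/w$, the function $\psi=\zeta f$ solves $(\partial_t+\hat v\cdot\nabla_x)\psi=\psi_0+\operatorname{div}_{v'}\psi_1$. By (H1), (H2) and the boundedness of $f$,
\[
\|\psi\|_{L^2}\lesssim_bw^{-2},\qquad\|\psi_0\|_{L^2}+\|\psi_1\|_{L^2}\lesssim_bw^{-1}.
\]
Take the Fourier transform in $(t,x)$, with dual variables $(\xi_0,\xi)$. On the support of $\psi$, the set of $v'$ with $|\xi_0+\hat v\cdot\xi|\le\alpha|\xi|$ has measure $O(\alpha)$, uniformly in $m/w$. Use Cauchy--Schwarz on this set. Away from it, use the equation and integrate by parts in $v'$. The part of $\rho$ with $|\xi|\gtrsim1/\ell$ then has $L^2$ norm
\[
\lesssim_bw^3\big(\alpha^{1/2}w^{-2}+\ell\alpha^{-3/2}w^{-1}\big)\lesssim w^{5/6}\qquad(\alpha=w^{-1/3}).
\]

For the low frequencies, the squared norm is at most $C\ell^{-3}$ times the time integral of the measure of pairs of particles at distance $\le\ell$. For pairs with relative velocity below $\vt$, use \eqref{vol}. For the others, use Lemma \ref{mor} for the full families, together with Step 1. The result is
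\[
\lesssim_bw^2\vt^2+z_w^2(w\ell\vt)^{-2}\lesssim z_w^2w^{5/3}\qquad(\vt=w^{-1/6}).
\]
This proves \eqref{avg}.

\step{4} A gain at high levels.

By \eqref{avg}, $\kappa_p\lesssim_\eta z_w\min(1,z_pQ^{-1/12})^c$. By \eqref{low},
\[
p\big(D_p^{1/2}+z_w^{1/2}D_p^{1/4}\big)\lesssim_\eta z_wQ(z_p^{-c}+\eps^c).
\]
The product is $\lesssim_\eta z_w^2Q\eps^c$, with a smaller $c$. Choosing $\eta=b^3\eps^{c'}$ in \eqref{masterest} gives $J_w(b)\lesssim_bz_w^3\eps^c$. Interpolation with \eqref{low} proves \eqref{goal}.

\step{5} Conclusion.

Let $b=\eps^{1/C_0}$. All the exponents above are independent of $C_0$. Since $q$ is constant along free motion, \eqref{qfacts} and Lemma \ref{mod} show that on any interval $I$ spent in $\Omega$, the change of $q$ is $\lesssim\int_I|\dot W|\,dt+\vt_0Q$. So a $b$-accelerated label has
\be\label{accel}
\sum_{w\gtrsim bQ}\int|\dot W|\mathbf 1_{\cR_w(b)}\,dt\gtrsim b^2Q .
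\ee
By \eqref{goal} and Chebyshev's inequality, such labels have measure at most $b^{-C}\eps^c/Q$. This proves (a) when $C_0$ is large.

Now assume the hypothesis of (b). The particles counted in $\cE_p(\eta)$ have $q\gtrsim\eta p$. So $\cE_p(\eta)\le\eps$ if $\eta p\ge C\eps Q$. Otherwise $z_p\gtrsim\eta/\eps$. In both cases $\cE_p(\eta)\lesssim_\eta\eps z_p^2$. With \eqref{goal}, a single piece therefore has $D_p(\eta)\lesssim_\eta\eps^cz_p^2$.

Apply Lemma \ref{master}, with $\kappa_p=1$, to a piece $I$ of level $w\gtrsim bQ$. With $\eta=b^3\eps^{c'}$,
\[
\int_I|\dot W|\,dt\le b^{-C}Q(\eta^{1/2}+\eta^{-C}\eps^c)\le b^{10}Q ,
\]
provided that $c'$ is small and then $C_0$ is large. So a piece that attains equality in its defining condition has length at least $b^3/2$. Each level is thus covered by $O(b^{-3})$ pieces, and the left side of \eqref{accel} is at most $b^5Q$. No label is $b$-accelerated. This proves Proposition \ref{local}, and with it Theorem \ref{main}.\qed

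\begin{thebibliography}{99}
\bibitem{Bi} L. Bigorgne. Global existence and modified scattering for the solutions to the Vlasov--Maxwell system with a small distribution function. \textit{Anal. PDE} 18 (2025), 629--714.
\bibitem{Bi2} L. Bigorgne. Asymptotic properties of the solutions to the Vlasov--Maxwell system in the exterior of a light cone. arXiv:1902.00764.
\bibitem{DL} R. DiPerna, P.-L. Lions. Global weak solutions of Vlasov--Maxwell systems. \textit{Comm. Pure Appl. Math.} 42 (1989), 729--757.
\bibitem{GJP} I. Gasser, P.-E. Jabin, B. Perthame. Regularity and propagation of moments in some nonlinear Vlasov systems. \textit{Proc. Roy. Soc. Edinburgh A} 130 (2000), 1259--1273.
\bibitem{GS84} R. Glassey, W. Strauss. Remarks on collisionless plasmas. \textit{Contemp. Math.} 28 (1984), 269--279.
\bibitem{GS86} R. Glassey, W. Strauss. Singularity formation in a collisionless plasma could occur only at high velocities. \textit{Arch. Ration. Mech. Anal.} 92 (1986), 59--90.
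\bibitem{GS87} R. Glassey, W. Strauss. Absence of shocks in an initially dilute collisionless plasma. \textit{Comm. Math. Phys.} 113 (1987), 191--208.
\bibitem{IR} R. Illner, G. Rein. Time decay of the solutions of the Vlasov--Poisson system in the plasma physical case. \textit{Math. Methods Appl. Sci.} 19 (1996), 1409--1413.
\bibitem{LS14} J. Luk, R. Strain. A new continuation criterion for the relativistic Vlasov--Maxwell system. \textit{Comm. Math. Phys.} 331 (2014), 1005--1027.
\bibitem{LS16} J. Luk, R. Strain. Strichartz estimates and moment bounds for the relativistic Vlasov--Maxwell system. \textit{Arch. Ration. Mech. Anal.} 219 (2016).
\bibitem{O} OpenAI. Global classical solutions of the three-dimensional relativistic Vlasov--Maxwell system. Preprint, September 2026, github.com/openai/math.
\bibitem{Pa} C. Pallard. On the boundedness of the momentum support of solutions to the relativistic Vlasov--Maxwell system. \textit{Indiana Univ. Math. J.} 54 (2005), 1395--1409.
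\bibitem{Pe} B. Perthame. Time decay, propagation of low moments and dispersive effects for kinetic equations. \textit{Comm. Partial Differential Equations} 21 (1996), 659--686.
\bibitem{W1} X. Wang. Large data global solution of the 3D RVM system with cylindrical symmetry I: Iterative smoothing scheme. arXiv:2203.01199.
\bibitem{W2} X. Wang. Large data global solution of the 3D RVM system with cylindrical symmetry II: Pointwise estimates. arXiv:2607.14685.
\bibitem{Z1} Z. Wang. Uniform velocity support for the repulsive Vlasov--Poisson system. arXiv:2611.30914.
\bibitem{Z2} Z. Wang. Global propagation of momentum moments for the relativistic Vlasov--Poisson system. arXiv:2612.01410.
\bibitem{WY} D. Wei, S. Yang. On the 3D relativistic Vlasov--Maxwell system with large Maxwell field. \textit{Comm. Math. Phys.} 383 (2021), 2275--2307.
\end{thebibliography}

\end{document}
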